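\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{{\mathbb R}}
\newcommand\V{{\mathcal V}}
\newcommand\CC{{\mathcal C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption A\!\!}

\begin{document}

\title[Embedded eigenvalues and Sobolev metrics]{Absence of embedded eigenvalues for metrics in unweighted Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a second order elliptic operator in $\R^n$, $n\ge3$, with leading coefficients in $I+H^s$, $s>n/2$, and with a potential in $L^{\frac{n+1}2}$. We show that $L$ has no positive eigenvalue. No weight, smallness or nontrapping condition is imposed, and the coefficients need not be Lipschitz. In dimension three the Lebesgue exponent is optimal. As a consequence, the Laplacian of every metric in $I+H^s$ is unitarily equivalent to the Euclidean one. The result also applies to Maxwell's equations in anisotropic media. Instead of a Carleman estimate for $L$ we use an uncertainty principle and a Monge--Amp\`ere type bound for the set of linear weights.
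\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and let
\begin{equation}\label{L}
Lu=-\nabla\cdot(a\nabla u)+b\cdot\nabla u+\nabla\cdot(cu)+Wu
\end{equation}
be an elliptic operator in $\R^n$ which approaches $-\Delta$ at infinity. A positive eigenvalue of $L$ describes a wave which never radiates, and the limiting absorption principle fails at its energy. One would like to exclude such eigenvalues under natural conditions on the coefficients.

For $-\Delta+W$ this problem is well understood. Kato \cite{Ka} treated $W=o(|x|^{-1})$. Ionescu and Jerison \cite{IJ} replaced pointwise decay by the translation invariant condition $W\in L^{n/2}$, and Koch and Tataru \cite{KT} reached $W\in L^{\frac{n+1}2}$. Examples in \cite{IJ,FS} show that this exponent is the largest possible. Ionescu and Schlag \cite{IS} developed the corresponding scattering theory. The proof in \cite{KT} has three parts, each based on Carleman estimates:
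\begin{enumerate}
\item an eigenfunction decays rapidly;
\item a rapidly decaying solution has compact support;
\item a compactly supported solution is zero.
\end{enumerate}

For the principal part no translation invariant theorem seems to be known. In \cite[Section 7]{KT} it is assumed that $|x||\nabla a|$ is small at infinity and that $|x|^2|\nabla^2a|$ is bounded. Pointwise decay or convexity at infinity is also required in \cite{ItS,BG}, and for Maxwell's equations in \cite{Ei,Pa}. The $L^p$ theory of Cossetti and Mandel \cite{CM} concerns isotropic media, for which the principal part is the Laplacian.

Hypotheses of this kind make radial weights pseudoconvex, and in an unweighted space nothing similar is available. For example, a conformal perturbation of size $R^{-1}$ on the unit neighborhood of a circle of radius $R$ turns that circle into a geodesic. Its $H^s$ norm is $O(R^{-1/2})$. So a smooth metric with all derivatives in $L^2$ can have closed geodesics outside every compact set. On the other hand some control of the derivatives of $a$ is necessary. Refining an example of Pli\'s \cite{Pl}, Filonov \cite{Fi} constructed compactly supported eigenfunctions for coefficients which are H\"older continuous of every order less than one.

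In this paper we remove the weights from all coefficients of $L$. In view of Maxwell's equations we allow weakly coupled systems. Thus $u=(u_1,\dots,u_m)$, and $a\nabla u$ stands for $(a_1\nabla u_1,\dots,a_m\nabla u_m)$. The potential $W$ and the components of $b$ and $c$ are complex $m\times m$ matrices. Nothing is lost by taking $m=1$ on a first reading. We fix $s>n/2$.

\begin{assumption}[The principal part]
The matrices $a_\nu(x)$ are real, symmetric and positive definite for every $x$, and $a_\nu-I\in H^s(\R^n)$.
\end{assumption}

\begin{assumption}[The lower order terms]
We have $b,c\in H^{s-1}(\R^n)$ and $W=W_1+W_2$, with $W_1\in L^{\frac n2}(\R^n)$ and $W_2\in L^{\frac{n+1}2}(\R^n)$.
\end{assumption}

We prove the following.

\begin{theorem}\label{main}
Suppose that A1 and A2 hold and that $\lambda>0$. If $u\in H^1_{loc}\cap L^2(\R^n)$ solves $Lu=\lambda u$, then $u\equiv0$.
\end{theorem}

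For instance, in $\R^3$ it is enough that $a-I\in H^2$, $b,c\in H^1$ and $W\in L^2$. To our knowledge the theorem is new even when $b=c=W=0$ and $a-I$ lies in every $H^s$.

If $c=-b^*$ and $W=W^*$, then $L$ is selfadjoint with form domain $H^1$. In this case we can describe the whole positive spectrum. Throughout the paper
\[
p=\frac{2(n+1)}{n-1},\qquad q=\frac{n+1}2,\qquad\text{so that}\quad \frac1{p'}-\frac1p=\frac1q .
\]

\begin{theorem}\label{lap}
Assume A1, A2, $c=-b^*$ and $W=W^*$. For every compact interval $J\subset(0,\infty)$,
\[
\sup_{\Re z\in J,\ 0<|\Im z|\le1}\|(L-z)^{-1}\|_{L^{p'}\to L^p}<\infty .
\]
The positive spectrum of $L$ is purely absolutely continuous. The wave operators of the pair $(L,-\Delta)$ exist and have range $1_{(0,\infty)}(L)L^2$.
\end{theorem}

\begin{corollary}\label{metric}
(a) If $g$ is a Riemannian metric on $\R^n$ with $g-I\in H^s$, then $\Delta_g$ is unitarily equivalent to $\Delta$.

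(b) If $r>\frac{n+1}2$, there are metrics with $g-I$ arbitrarily small in $W^{2,r}$ such that $-\Delta_g$ has the eigenvalue $1$.

(c) Let $n=3$ and $r>3/2$. Eigenvalues are absent for all metrics in $I+W^{2,r}$ if and only if $r\le2$.
\end{corollary}

For $n\ge4$ we do not know whether the exponent $2$ in A1 can be raised to $\frac{n+1}2$. We also do not treat the long range terms allowed in \cite{KT}.

The first of the three steps is perturbative, and we derive it from the estimates of \cite{IS,KT}. The difficulty lies in the second step, where pseudoconvexity fails. The third step is not classical either, since $a$ is not Lipschitz as required in \cite{AKS}.

We treat both by looking at all the functions $e^{k\cdot x}u$, $|k|\approx\tau$, at once. On a ball where the coefficients can be frozen, such a function has its frequencies near a set of codimension two. It must therefore spread in two directions. Its covariance matrix is the Hessian of a convex function of $k$, and the $2\times2$ minors of such a Hessian have bounded integrals. So each region of space can account only for a small set of $k$. The total measure of these sets is controlled by the square of the $H^s$ norm of the coefficients, and if this is small then some $k$ is left over.

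The idea of moving a solution by varying a linear weight is due to Wolff \cite{Wo}. It was used for gradient potentials there and in \cite{KT1,KT}. Our bound for the minors replaces his covering lemma, and is proved like Aleksandrov's maximum principle. The norms in Section \ref{local} are of the type used by Haberman and Tataru \cite{HT}.

In Section \ref{outline} we state two propositions and deduce Theorem \ref{main} from them. The first is proved in Section \ref{decay}, the second in Sections \ref{local} and \ref{count}. Section \ref{scatt} contains the proofs of Theorem \ref{lap} and Corollary \ref{metric}, and Section \ref{maxwell} deals with Maxwell's equations. Two facts about Sobolev spaces are left for the appendix.

\section{Exponential weights and embedded eigenvalues}\label{outline}

We write $tB$ for the ball concentric with $B$ and $t$ times as large. We use Caccioppoli's inequality in the following form. Let $D$ be a ball of radius $\rho\le1$ on which the $L^n$ norms of $b,c$ and the $L^{n/2}$ norm of $W$ are small in terms of the ellipticity. If $(L-\lambda)u=F$ in $D$ and $|\lambda|\lesssim1$, then
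\begin{equation}\label{cacc}
\|\nabla u\|_{L^2(\frac12D)}\lesssim\rho^{-1}\|u\|_{L^2(D)}+\|F\|_{H^{-1}(D)} .
\end{equation}
Since $H^{s-1}\subset L^n$, this applies to all sufficiently small balls.

Let $\psi_\gamma=\psi(\cdot-\gamma)$, $\gamma\in\mathbb Z^n$, be a smooth partition of unity with $\supp\psi\subset(-1,1)^n$. For a weight $\omega>0$ we set
\[
\|u\|_{Y_\omega}=\big\|\omega(\gamma)\|\psi_\gamma u\|_{H^1}\big\|_{l^p},\qquad
\|F\|_{Z_\omega}=\big\|\omega(\gamma)\|\psi_\gamma F\|_{H^{-1}}\big\|_{l^{p'}},
\]
and we drop the index when $\omega=1$. Then $Z$ is the dual of $Y$, and
\[
H^1\subset Y\subset L^p,\qquad L^{p'}\subset Z\subset H^{-1}.
\]

\begin{proposition}\label{pdecay}
Assume A1 and A2. Let $u\in Y$ solve $Lu=u$ and satisfy
\begin{equation}\label{avg}
\lim_{R\to\infty}R^{-1}\int_{|x|<R}|u|^2dx=0 .
\end{equation}
Then $e^{\sigma|x|}u\in L^2$ for every $\sigma>0$.
\end{proposition}

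The second proposition is the core of the paper. It involves the boxes
\[
\Gamma_\theta=[-\theta,\theta]^{n-1}\times[1,2].
\]

\begin{proposition}\label{psupp}
For each $\Lambda\ge1$ there is $\theta_0=\theta_0(n,m,s,\Lambda)\in(0,n^{-1/2})$ with the following property. Let $a^0_\nu$ be constant real symmetric matrices with $\Lambda^{-1}\le a^0_\nu\le\Lambda$, and let $0<\theta\le\theta_0$. Suppose that the $a_\nu$ are real symmetric, that $W$ is as in A2, and that
\begin{equation}\label{small}
\epsilon:=\|a-a^0\|_{H^s}+\|b\|_{H^{s-1}}+\|c\|_{H^{s-1}}\le\theta_0\,\theta^{1/2}.
\end{equation}
Let $K\ne\emptyset$ be compact and $\lambda\in\{0,1\}$. Assume that $u\in H^1_{loc}(\R^n)$ solves $Lu=\lambda u$ outside $K$, and that $e^{\sigma|x|}u\in L^2$ for all $\sigma$. Then $u$ vanishes in the open set
\begin{equation}\label{cone}
\{x:\ k\cdot x>\max_{y\in K}k\cdot y\ \text{ for all }k\in\Gamma_\theta\}.
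\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We show more generally that every solution $u\in Y$ of $Lu=\lambda u$ which satisfies \eqref{avg} is zero. This suffices, because an $L^2$ solution lies in $H^1$ by \eqref{cacc}. After a dilation, $\lambda=1$.

{\bf STEP 1:} By Proposition \ref{pdecay}, $u$ decays faster than every exponential.

{\bf STEP 2:} We show that $u$ has compact support. Let $\chi\in C_0^\infty(B(0,2))$ equal $1$ on $B(0,1)$. Multiply $a-I$, $b$ and $c$ by $1-\chi(x/R)$. For large $R$ the new coefficients satisfy \eqref{small} with $a^0=I$ and $\theta=\theta_0$, and $u$ solves the new equation outside $K=\overline{B(0,2R)}$. Since $|k|\le3$ on $\Gamma_\theta$, the set \eqref{cone} contains $te_n$ for $t>6R$. The hypotheses are invariant under rotations, so $u=0$ for $|x|>6R$.

{\bf STEP 3:} Suppose that $u\not\equiv0$. After a rigid motion we have $0\in\supp u\subset\{x_n\le0\}$. Put $a^0=a(0)$ and take $\theta_0$ from Proposition \ref{psupp}. For small $\theta,r>0$ let
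\[
\kappa=5\sqrt n\,\theta,\qquad\Phi(y)=(y',y_n+\kappa|y'|^2),\qquad\tilde u(y)=u(r\Phi(y)).
\]
Then $0\in\supp\tilde u\subset\{y_n\le-\kappa|y'|^2\}$. The map $\Phi$ preserves volume. With $G=(D\Phi)^{-1}$, the function $\tilde u$ therefore solves $\tilde L\tilde u=0$, where
\[
\tilde a=Ga(r\Phi)G^T,\quad\tilde b=rGb(r\Phi),\quad\tilde c=rGc(r\Phi),\quad\tilde W=r^2(W(r\Phi)-1).
\]
Let $\chi_1=\chi(\cdot/3)$. By Lemma \ref{blow}, as $r\to0$,
\[
\chi_1\tilde b,\ \chi_1\tilde c\to0\ \text{ in }H^{s-1},\qquad
\chi_1(\tilde a-a^0)\to\chi_1(Ga^0G^T-a^0)\ \text{ in }H^s .
\]
The last limit has norm $O(\theta)$. We choose first $\theta$ and then $r$ so small that $a^0+\chi_1(\tilde a-a^0)$, $\chi_1\tilde b$ and $\chi_1\tilde c$ satisfy \eqref{small}.

With these coefficients, the potential $\chi_1\tilde W$ and $\lambda=0$, the function $\chi\tilde u$ is a solution outside
\[
K=\{1\le|y|\le2,\ y_n\le-\kappa|y'|^2\}.
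\]
On $K$ we have $y_n\le-\kappa/2$. Hence $k\cdot y\le2\sqrt n\,\theta-\kappa/2<0$ for $y\in K$ and $k\in\Gamma_\theta$. So the origin belongs to \eqref{cone}, and $\tilde u$ vanishes near it. This is a contradiction.
\end{proof}

\section{Decay faster than every exponential}\label{decay}

In this section we prove Proposition \ref{pdecay}. We use two known bounds of the form
\begin{equation}\label{carl}
\|\omega v\|_{L^p}\le C\|\omega(\Delta+1)v\|_{L^{p'}} .
\end{equation}
In both cases the cited result has stronger norms.

\begin{itemize}
\item[(IS)] By \cite[Theorem 1.2]{IS}, \eqref{carl} holds for
\[
\omega=(1+|x|^2)^N(1+\varepsilon|x|^2)^{-N},\qquad N\ge0,\quad0<\varepsilon\le1,
\]
with $C$ independent of $\varepsilon$, if $v$ and its derivatives belong to $L^p$ and satisfy \eqref{avg}.
\item[(KT)] Let $\omega=e^{h(\ln|x|)}$, where $h(0)=0$ and
\[
h'(t)=1+(\tau e^{t/2}-1)\frac{\tau^2}{\tau^2+\varepsilon e^t}.
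\]
By \cite[Proposition 4]{KT} with $V=1$ and $\tau_1=1$, \eqref{carl} holds if $v$ is supported in $|x|>1$ and $|x|^{1/2}v\in L^2$. The constant is uniform for large $\tau$ and small $\varepsilon>0$.
\end{itemize}

We call $\omega$ a $\sigma$-weight if $\ln\omega$ has Lipschitz constant at most $\sigma$. Let $\V=L+\Delta$, $B_\gamma=B(\gamma,2n)$ and
\[
v_\gamma=\|a-I\|_{L^\infty(B_\gamma)}+\|b\|_{L^n(B_\gamma)}+\|c\|_{L^n(B_\gamma)}+\|W\|_{L^{n/2}(B_\gamma)} .
\]
By Sobolev embedding the first three terms are square summable in $\gamma$. The last one is in $l^q$, and $q\ge2$. Hence $(v_\gamma)\in l^q$. Moreover
\[
\|\psi_\gamma\V u\|_{H^{-1}}\lesssim v_\gamma\|u\|_{H^1(B_\gamma)} .
\]
For any $\sigma$-weight and any $R$, H\"older's inequality gives
\begin{equation}\label{tail}
\|\V u\|_{Z_\omega}\le C_\sigma\|v_\gamma\|_{l^q(|\gamma|>R)}\|u\|_{Y_\omega}+C_{\sigma,R}\,\omega(0)\|u\|_{H^1(|x|<R+2n)} .
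\end{equation}

A perturbation of second order cannot be inserted in \eqref{carl}, so we first smooth $u$. Let $S=e^{\Delta+1}$ and $U=Su$.

\begin{lemma}\label{transfer}
Let $\omega$ be a $\sigma$-weight and let $u\in Y\cap Y_\omega$ solve $Lu=u$. If
\begin{equation}\label{hyp}
\|\omega U\|_{L^p}\le A\big(\|\omega(\Delta+1)U\|_{L^{p'}}+\omega(0)\|u\|_Y\big),
\end{equation}
then $\|u\|_{Y_\omega}\le C\omega(0)\|u\|_Y$, where $C$ depends only on $\sigma$, $A$ and $L$.
\end{lemma}

\begin{proof}
Let $T=\int_0^2e^{t(\Delta+1)}dt$. Since $(\Delta+1)u=\V u$, we have
\[
u=SU-T\V u,\qquad(\Delta+1)U=S\V u .
\]
The operator $T$ maps $H^{-1}$ to $H^1$. Its kernel is smooth away from the origin, and decays like a Gaussian together with its derivatives. The kernel of $S$ is a Gaussian. Hence the operators
\[
T:Z_\omega\to Y_\omega,\qquad S:Z_\omega\to\omega^{-1}L^{p'},\qquad S:\omega^{-1}L^p\to Y_\omega
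\]
have norms bounded in terms of $\sigma$. With \eqref{hyp} this yields
\[
\|u\|_{Y_\omega}\le C(\|\V u\|_{Z_\omega}+\omega(0)\|u\|_Y).
\]
Now use \eqref{tail} with $R$ large, and absorb the first term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pdecay}]
We apply the lemma three times.

The weights in (IS) are bounded $2N$-weights, and $v=U$ is admissible in (IS). Letting $\varepsilon\to0$ in the conclusion of the lemma, we find that $u\in Y_\omega$ for every polynomial weight.

Next let $\zeta$ be smooth, with $\zeta=0$ for $|x|\le2$ and $\zeta=1$ for $|x|\ge3$. If a $\sigma$-weight satisfies \eqref{carl} for $v=\zeta U$, then it satisfies \eqref{hyp} with $A$ depending only on $C$ and $\sigma$. We extend the weights in (KT) by $1$ to the unit ball. They are $\tau$-weights, and they grow linearly when $\varepsilon>0$. As $\varepsilon\downarrow0$ they increase to $e^{2\tau(\sqrt\rho-1)}$, where $\rho=\max(1,|x|)$. So the lemma shows that $u\in Y_\omega$ for $\omega=e^{t\sqrt\rho}$ and every $t$. By monotone convergence, \eqref{carl} holds for these weights and $v=\zeta U$, uniformly for $t\ge t_0$.

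Finally fix $\sigma>0$, and for $t_1\ge t_0+1$ define
\[
\omega_{t_1}(x)^p=\int_{t_0}^{t_1}e^{p(t\sqrt\rho-t^2/4\sigma)}dt
=e^{p\sigma\rho}\int_{t_0}^{t_1}e^{-p(t-2\sigma\sqrt\rho)^2/4\sigma}dt .
\]
We raise the previous estimates to the power $p$ and integrate them against $e^{-pt^2/4\sigma}dt$. Since $p\ge p'$, Minkowski's inequality gives \eqref{carl} for $\omega_{t_1}$ and $v=\zeta U$, with the same constant.

We have $\partial_\rho\ln\omega_{t_1}=\bar t/(2\sqrt\rho)$, where $\bar t$ is the mean of the Gaussian above restricted to $[t_0,t_1]$. As $\bar t\le t_0+2\sigma\sqrt\rho+C\sqrt\sigma$, each $\omega_{t_1}$ is a $C_\sigma$-weight. Also $\omega_{t_1}(0)\le C_\sigma$ and $u\in Y_{\omega_{t_1}}$. We apply the lemma and let $t_1\to\infty$. Since $\omega_\infty\ge c_\sigma e^{\sigma|x|}$ and $\sigma$ is arbitrary, the proposition follows.
\end{proof}

\section{A local uncertainty estimate}\label{local}

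In this section and the next we assume the hypotheses of Proposition \ref{psupp}. Implicit constants depend only on $n,m,s,\Lambda$. We take $\theta_0$ so small that $(2\Lambda)^{-1}\le a_\nu\le2\Lambda$ and that
\begin{equation}\label{kn}
|k|\approx\tau,\qquad(a_\nu(x)k)_n\gtrsim\tau\qquad\text{for }k\in\tau\Gamma_\theta .
\end{equation}
Here $\tau$ is a large parameter. For a ball $B$ of radius $\ell$ we define
\begin{align*}
A(B)&=\sup_{x,y\in B}|a(x)-a(y)|+\sup_{y\in\R^n}\big\||b|+|c|\big\|_{L^n(B\cap B(y,1))},\\
M(B)&=\|W_1\|_{L^{n/2}(B)}+\|W_2\|_{L^q(B)},\\
E(B)&=\tau\ell\,A(B)+\ln(2+\tau\ell)\,M(B).
\end{align*}
The quantity $E(B)$ increases with $B$. By a \emph{thin set of width $d$} we mean the $d$-neighborhood of a line, or of a hyperplane $\{x_n=\mathrm{const}\}$.

\begin{lemma}\label{unc}
There is $\eta=\eta(n,m,\Lambda)>0$ such that the following holds for large $\tau$. Let $B$ be a ball of radius $\ell$ with $E(B)\le\eta$, and let $Lu=\lambda u$ in $B$. Let $k\in\tau\Gamma_\theta$ and $w=e^{k\cdot x}u$. If $(\tau\ell)^{-1}\le\delta\le1$ and $T$ is a thin set of width $\delta\ell$, then
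\[
\int_{T\cap\frac14B}|w|^2dx\lesssim\delta^{1/2}\int_B|w|^2dx .
\]
\end{lemma}

\begin{proof}
{\bf (i) The norms.} Let $x_0$ be the center of $B$. We put
\[
P_\nu(\xi)=a_\nu(x_0)(\xi+ik)\cdot(\xi+ik)-\lambda,\qquad
\|f\|_X^2=\sum_\nu\int\Big(|P_\nu|+\frac\tau\ell\Big)|\hat f_\nu|^2d\xi,
\]
and $\|f\|_{H^1_\tau}=\|\nabla f\|_{L^2}+\tau\|f\|_{L^2}$. We claim that
\begin{gather}
\|f\|_{H^1_\tau}^2\lesssim\tau\ell\,\|f\|_X^2,\label{e1}\\
\|f\|_{L^r}^2\lesssim\ln(2+\tau\ell)\|f\|_X^2,\qquad p\le r\le\tfrac{2n}{n-2}.\label{e2}
\end{gather}
These are estimates for a single component, so we omit $\nu$. The first holds because $\tau\ell\ge1$ and $|P|\gtrsim|\xi|^2$ for $|\xi|\gg\tau$.

For the second, a linear change of variables gives $\Re P=|\xi|^2-\varkappa^2$ with $\varkappa\approx\tau$. Outside the shell $\varkappa/2\le|\xi|\le2\varkappa$ we have $|P|\gtrsim\tau^2+|\xi|^2$, and Sobolev's inequality applies. On the sphere $S_\rho$ of radius $\rho\approx\tau$, the Stein--Tomas theorem \cite{To} bounds the extension operator from $L^2(S_\rho)$ to $L^r$ by $C\rho^{\frac{n-1}2-\frac nr}\lesssim\tau^{1/2}$. So the part of $f$ in the shell has $L^r$ norm at most a constant times
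\[
\tau^{1/2}\int_{\varkappa/2}^{2\varkappa}\|\hat f\|_{L^2(S_\rho)}d\rho
\lesssim\Big(\int_{\varkappa/2}^{2\varkappa}\frac{d\rho}{|\rho-\varkappa|+\ell^{-1}}\Big)^{1/2}\|f\|_X .
\]
This proves \eqref{e2}.

{\bf (ii) Freezing the coefficients.} The operator $L_k=e^{k\cdot x}(L-\lambda)e^{-k\cdot x}$ is obtained from $L-\lambda$ by replacing $\nabla$ with $\nabla-k$. Sobolev's inequality on unit cubes gives
\begin{equation}\label{bg}
\big\|(|b|+|c|)g\big\|_{L^2(B)}\lesssim A(B)\|g\|_{H^1_\tau}.
\end{equation}
Let $f,g\in H^1$, with $f$ supported in $B$. By \eqref{e1}, \eqref{e2}, \eqref{bg} and H\"older's inequality,
\begin{equation}\label{freeze}
|\langle(L_k-P(D))f,g\rangle|\lesssim E(B)\|f\|_X\|g\|_X .
\end{equation}

Choose $\chi\in C_0^\infty(\frac12B)$ with $\chi=1$ on $\frac14B$ and $|\nabla\chi|\lesssim\ell^{-1}$, and let $f=\chi w$. Since $L_kw=0$ in $B$,
\[
\langle L_kf,g\rangle=\int wa\nabla\chi\cdot(\nabla+k)\bar g-\bar g\,a(\nabla-k)w\cdot\nabla\chi+\big((b+c)\cdot\nabla\chi\big)w\,\bar g\,dx .
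\]
If $\eta$ is small, \eqref{cacc} applies on the balls of radius $1/(2\tau)$ centered in $\frac12B$. On each of them $e^{k\cdot x}$ is constant up to a bounded factor. Summation gives
\[
\|(\nabla-k)w\|_{L^2(\frac12B)}\lesssim\tau\|w\|_{L^2(B)} .
\]
Together with \eqref{bg} and \eqref{e1}, this shows that
\[
|\langle L_kf,g\rangle|\lesssim\ell^{-1}\|w\|_{L^2(B)}\|g\|_{H^1_\tau}\lesssim(\tau/\ell)^{1/2}\|w\|_{L^2(B)}\|g\|_X .
\]
We take $\hat g_\nu=(P_\nu/|P_\nu|)\hat f_\nu$, so that $\|g\|_X=\|f\|_X$. Then \eqref{freeze} yields
\[
\|f\|_X^2=\langle P(D)f,g\rangle+\frac\tau\ell\|f\|_{L^2}^2
\lesssim\eta\|f\|_X^2+\Big(\frac\tau\ell\Big)^{1/2}\|w\|_{L^2(B)}\|f\|_X+\frac\tau\ell\|w\|^2_{L^2(B)}.
\]
For small $\eta$ we conclude that
\begin{equation}\label{fX}
\|f\|_X^2\lesssim\frac\tau\ell\|w\|_{L^2(B)}^2 .
\end{equation}

{\bf (iii) Spreading.} We again consider one component, and we may assume that $\delta$ is small. Let
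\[
\Sigma=\{\xi:\ |P(\xi)|\le\delta^{-1/2}\tau/\ell\}.
\]
By \eqref{fX}, the part of $f$ with frequencies outside $\Sigma$ has squared $L^2$ norm $\lesssim\delta^{1/2}\|w\|_{L^2(B)}^2$.

Now let $f^j$ be the restriction of $f$ in frequency to a subset of $\Sigma$ on which $|\partial_jP|\gtrsim\tau$. On each line parallel to $e_j$ the function $P$ is a quadratic polynomial, and every point lies within distance $2|P|/|\partial_jP|$ of one of its two roots. So the subset meets each such line in measure $\lesssim\delta^{-1/2}\ell^{-1}$. By Cauchy--Schwarz in $\xi_j$ and Plancherel's theorem in the other variables,
\begin{equation}\label{slab}
\int_{|x_j-t|\le\delta\ell}|f^j|^2dx\lesssim\delta^{1/2}\|f\|_{L^2}^2\qquad\text{for all }t\in\R .
\end{equation}

If $T$ is the neighborhood of a hyperplane we use \eqref{slab} with $j=n$. This is allowed on all of $\Sigma$, because $\Im\partial_nP=2(a(x_0)k)_n\gtrsim\tau$ by \eqref{kn}.

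If $T$ is the neighborhood of a line, we rotate so that the line is parallel to $e_n$. It is then enough to show that $\max_{j<n}|\partial_jP|\gtrsim\tau$ on $\Sigma$, for we can split $\Sigma$ accordingly and use \eqref{slab} for each $j<n$. The complex vector $z=\frac12\nabla P=a(x_0)(\xi+ik)$ satisfies
\[
|z|\gtrsim\tau,\qquad P+\lambda=a(x_0)^{-1}z\cdot z .
\]
If $(z_1,\dots,z_{n-1})$ were much smaller than $z$, the term with $z_n^2$ would dominate and $|P+\lambda|\gtrsim\tau^2$. But $\delta\tau\ell\ge1$ implies $|P+\lambda|\le\delta^{1/2}\tau^2+1$ on $\Sigma$. This is impossible for small $\delta$ and large $\tau$.
\end{proof}

\section{Counting the weights}\label{count}

We first show that a measure cannot be spread out for too many weights.

\begin{lemma}\label{convex}
Let $\mu\ne0$ be a finite positive measure supported in a ball of radius $r$, and let $\mu_k$ be the probability measure proportional to $e^{2k\cdot x}\mu$. Let $G$ be the set of $k\in\tau\Gamma_\theta$ such that $\mu_k(T)\le\frac12$ for every thin set $T$ of width $d$. Then $G$ has outer measure
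\[
|G|\lesssim(\theta\tau)^{n-2}r^2d^{-4}.
\]
\end{lemma}

\begin{proof}
The function $N(k)=\frac12\ln\int e^{2k\cdot x}d\mu$ is smooth and convex. Its gradient is the barycenter $\bar x$ of $\mu_k$, and its Hessian is twice the covariance matrix $C$ of $\mu_k$.

Let $k\in G$. The condition on hyperplanes gives $C_{nn}\ge d^2/2$. Moreover
\[
\sum_{j<n}\Big(C_{jj}-\frac{C_{jn}^2}{C_{nn}}\Big)=\int\sum_{j<n}\Big(x_j-\bar x_j-\frac{C_{jn}}{C_{nn}}(x_n-\bar x_n)\Big)^2d\mu_k\ge\frac{d^2}2,
\]
because the integrand is at least the squared distance to the line on which it vanishes. Multiplying the two inequalities we get
\[
\sum_{j<n}\det D^2_{(k_j,k_n)}N\ge d^4\qquad\text{on }G .
\]
Fix all variables except $(k_j,k_n)$. The gradient of a convex function is injective where its Hessian is nonsingular, and here its image lies in a disc of radius $r$. Hence
\[
\int_{\R^2}\det D^2_{(k_j,k_n)}N\,dk_jdk_n\le\pi r^2 .
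\]
It remains to integrate the other $n-2$ variables over $[-\theta\tau,\theta\tau]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psupp}]
Suppose that a point $x_*\in\supp u$ lies in \eqref{cone}. By compactness there is $d_0>0$ such that, with $\Omega=\{x:\dist(x,K)>d_0\}$,
\[
k\cdot x\ge k\cdot y+d_0\qquad\text{for }x\in B(x_*,d_0),\ y\notin\Omega,\ k\in\Gamma_\theta .
\]
Write $w_k=e^{k\cdot x}u$. For large $\tau$ it follows that
\begin{equation}\label{mass}
0<\int_{\R^n}|w_k|^2dx\le2\int_\Omega|w_k|^2dx<\infty,\qquad k\in\tau\Gamma_\theta .
\end{equation}

{\bf (i) A covering.} Let $\ell(x)$ be the supremum of the radii of the balls $B$ centered at $x$ such that $B\cap K=\emptyset$ and $E(B)\le\eta$. Set $\ell=0$ on $K$. Both conditions pass to smaller balls, so $\ell$ has Lipschitz constant $1$.

For fixed $t$ we have $E(B(x,t/\tau))\to0$ as $\tau\to\infty$, uniformly in $x$. This is because $a$ is uniformly continuous and $|b|^n$, $|c|^n$, $|W_1|^{n/2}$, $|W_2|^q$ are integrable. Hence
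\begin{equation}\label{large}
\inf_\Omega\tau\ell(x)\to\infty\qquad\text{as }\tau\to\infty .
\end{equation}

Choose a maximal set of points $x_i\in\Omega$ for which the balls $B(x_i,\ell(x_i)/20)$ are disjoint. Put $\ell_i=\ell(x_i)/2$ and $B_i=B(x_i,\ell_i)$. The Lipschitz property shows that the balls $\frac14B_i$ cover $\Omega$, and that no point lies in more than $C_0=C_0(n)$ of the $B_i$. Lemma \ref{unc} applies to every $B_i$. From \eqref{mass} we get
\begin{equation}\label{double}
0<\sum_i\int_{B_i}|w_k|^2dx\le2C_0\sum_i\int_{\frac14B_i}|w_k|^2dx<\infty .
\end{equation}

{\bf (ii) Clusters.} We divide the balls $B_i$, independently of $k$, into clusters $\CC$. The balls in $\CC$ will have radii in $[\ell_\CC,2\ell_\CC)$ and will lie in a ball of radius $r_\CC$. We claim that this can be done so that
\begin{equation}\label{cost}
\sum_\CC r_\CC^2\,\ell_\CC^{-4}\lesssim(\epsilon^2+o(1))\tau^2\qquad\text{as }\tau\to\infty .
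\end{equation}
For each $i$, either $\ell(x_i)=\dist(x_i,K)$ or $E(4B_i)>\eta$. So we can assign $B_i$ to one of three types. In the first two, each ball forms its own cluster and contributes $\ell_i^{-2}$ to \eqref{cost}.

\emph{Type 1: $\ell(x_i)=\dist(x_i,K)$.} Then $\ell_i\ge d_0/2$, and the number of these balls in each dyadic range of radii is bounded in terms of $K$ and $d_0$. Their total contribution is bounded independently of $\tau$.

\emph{Type 2: $\ln(2+4\tau\ell_i)M(4B_i)>\eta/2$.} Then
\[
\int_{4B_i}|W_1|^{n/2}+|W_2|^q\,dx\gtrsim\ln^{-q}(2+\tau\ell_i).
\]
The balls $4B_i$ with $\ell\le\ell_i<2\ell$ have bounded overlap. So at most $C_W\ln^q(2+\tau\ell)$ of them are of this type. Their total contribution is at most
\[
C_W\tau^2\sum_{\ell\text{ dyadic}}(\tau\ell)^{-2}\ln^q(2+\tau\ell),
\]
where only the values of $\ell$ allowed by \eqref{large} occur. This is $o(\tau^2)$.

\emph{Type 3: $4\tau\ell_iA(4B_i)>\eta/2$.} Lemma \ref{cubes} attaches numbers $e_Q$ with $\sum e_Q^2\lesssim\epsilon^2$ to the dyadic cubes $Q$ of side $r_Q\le1$. It also provides a cube $Q_i$ which meets $4B_i$ and satisfies
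\begin{equation}\label{stop}
\tau e_{Q_i}\,\ell_i\min(1,\ell_i/r_{Q_i})\gtrsim1 .
\end{equation}
For each $Q$ and each dyadic $\ell$, we form a cluster from the balls with $Q_i=Q$ and $\ell\le\ell_i<2\ell$. It has $r_\CC\lesssim\max(r_Q,\ell)$. If it is not empty, then \eqref{stop} gives
\[
r_\CC^2\,\ell^{-4}\lesssim\big(\ell\min(1,\ell/r_Q)\big)^{-2}\lesssim\tau^2e_Q^2 .
\]
The middle expression decreases geometrically in $\ell$. So all the clusters attached to $Q$ together contribute $\lesssim\tau^2e_Q^2$. Summation in $Q$ completes the proof of \eqref{cost}.

{\bf (iii) The count.} To each cluster we associate the measure
\[
\mu^\CC=\sum_{B_i\in\CC}1_{\frac14B_i}|u|^2dx,
\]
which does not depend on $k$. Let $k\in\tau\Gamma_\theta$. By \eqref{double} there is a cluster such that
\[
0<\sum_{B_i\in\CC}\int_{B_i}|w_k|^2dx\le2C_0\int e^{2k\cdot x}d\mu^\CC .
\]
Summing Lemma \ref{unc} over this cluster, we obtain $\mu^\CC_k(T)\lesssim\delta^{1/2}$ for every thin set $T$ of width $\delta\ell_\CC$. We fix $\delta=\delta(n,m,\Lambda)$ so that this is at most $\frac12$. The condition $\delta\tau\ell_i\ge1$ holds for large $\tau$ by \eqref{large}.

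Thus $\tau\Gamma_\theta$ is covered by the sets $G$ which Lemma \ref{convex} associates to the measures $\mu^\CC$, with $d=\delta\ell_\CC$. By \eqref{cost},
\[
\theta^{n-1}\tau^n\lesssim(\theta\tau)^{n-2}\sum_\CC r_\CC^2\,\ell_\CC^{-4}\lesssim\theta^{n-2}\tau^n(\epsilon^2+o(1)).
\]
Letting $\tau\to\infty$ we find $\theta\lesssim\epsilon^2\le\theta_0^2\theta$. This is false if $\theta_0$ is small enough.
\end{proof}

\section{Scattering theory and Riemannian metrics}\label{scatt}

We use the argument of Agmon \cite{Ag} in the setting of \cite{IS}. Our perturbation $\V$ is not compact, and \eqref{cacc} takes the place of compactness.

\begin{proof}[Proof of Theorem \ref{lap}]
Let $\|u\|_{B^*}=\sup_{R\ge1}R^{-1/2}\|u\|_{L^2(|x|<R)}$. For $z$ as in the theorem, $R_0(z)=(-\Delta-z)^{-1}$ is uniformly bounded from $L^{p'}$ to $L^p\cap B^*$. This is due to Kenig, Ruiz and Sogge and to Ruiz and Vega; see \cite[Theorem 1.1]{IS}. The operator $R_1=(1-\Delta)^{-1}$ maps $Z$ to $H^1\cap L^{p'}$, $L^p$ to $Y$, and $B^*$ to itself. Since
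\[
R_0(z)=R_1+(z+1)R_1^2+(z+1)^2R_1R_0(z)R_1,
\]
the operators $R_0(z):Z\to Y\cap B^*$ are uniformly bounded.

For $F\in C_0^\infty$ and $\lambda\in J$, the limit $R_0(\lambda+i0)F$ exists in $L^2_{loc}$. Its asymptotic expansion and Green's formula give
\begin{equation}\label{flux}
\lim_{R\to\infty}R^{-1}\int_{|x|<R}|R_0(\lambda+i0)F|^2dx=\lambda^{-1/2}\,\Im\langle R_0(\lambda+i0)F,F\rangle .
\end{equation}
By density, both statements extend to $F\in Z$.

We claim that $(L-z)^{-1}:Z\to Y$ is uniformly bounded. If not, there are $z_j$ and $u_j\in H^1$ with
\[
\|u_j\|_Y=1,\qquad f_j=(L-z_j)u_j\to0\ \text{ in }Z .
\]
Since $L$ is selfadjoint and $Z\subset H^{-1}$, we have $\Im z_j\to0$. We pass to a subsequence with $z_j\to\lambda\in J$ and, say, $\Im z_j>0$. We may also assume that $u_j\to u\in Y$ weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$. Then $Lu=\lambda u$.

By \eqref{cacc} the convergence is strong in $H^1_{loc}$, and then \eqref{tail} gives $\V u_j\to\V u$ in $Z$. From
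\[
u_j=R_0(z_j)(f_j-\V u_j)
\]
we obtain $\V u\ne0$ and $u=-R_0(\lambda+i0)\V u$. As $\V$ is symmetric, $\langle u,\V u\rangle$ is real. So \eqref{flux} shows that $u$ satisfies \eqref{avg}. By the form of Theorem \ref{main} proved in Section \ref{outline} we have $u=0$, a contradiction.

The claim implies the resolvent bound and, by Stone's formula, the absolute continuity. For the wave operators, consider the Hilbert space $\mathcal H=\bigoplus_\gamma H^1(B_\gamma)$ and the bounded map
\[
\mathcal A:Y\to\mathcal H,\qquad\mathcal Au=(v_\gamma^{1/2}u|_{B_\gamma})_\gamma .
\]
Since $|\langle\V u,u'\rangle|\lesssim\|\mathcal Au\|\|\mathcal Au'\|$, we have $\V=\mathcal A^*\mathcal T\mathcal A$ with $\mathcal T$ bounded on $\mathcal H$. The operators $\mathcal A(L-z)^{-1}\mathcal A^*$ and $\mathcal AR_0(z)\mathcal A^*$ are uniformly bounded. Hence $\mathcal A$ is smooth in the sense of Kato on every $J$, both for $L$ and for $-\Delta$. The theorem on locally smooth perturbations \cite[Theorem XIII.31]{RS} then gives existence and completeness of the wave operators on every $J$.
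\end{proof}

\begin{proof}[Proof of Corollary \ref{metric}]
(a) Multiplication by $(\det g)^{1/4}$ is unitary from $L^2(\sqrt{\det g}\,dx)$ to $L^2(dx)$. It turns the form of $-\Delta_g$ into
\[
\int g^{-1}(\nabla-\beta)u\cdot(\nabla-\beta)\bar u\,dx,\qquad\beta=\tfrac14\nabla\ln\det g\in H^{s-1}.
\]
This is \eqref{L} with $a=g^{-1}$, $c=-b=g^{-1}\beta\in H^{s-1}$ and $W=g^{-1}\beta\cdot\beta\in L^{n/2}$. The operator is nonnegative and has trivial kernel. So the wave operators of Theorem \ref{lap} are unitary.

(b) By \cite[Theorem 2.1]{FS}, which builds on \cite{IJ}, there are real potentials $V_j$ with
\[
|V_j(x)|\le C(j+|x_1|+x_2^2+\dots+x_n^2)^{-1}
\]
such that $-\Delta+V_j$ has an $L^2$ eigenfunction $u_j$ with eigenvalue $1$. In particular $V_j\to0$ in $L^r\cap L^\infty$. We look for $\varphi=1+f$ with
\[
\Delta\varphi+(1-V_j)\varphi=\varphi^{\frac{n+2}{n-2}},
\qquad\text{that is,}\quad
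\Big(\Delta-\frac4{n-2}\Big)f=V_j(1+f)+O(f^2).
\]
For large $j$ the contraction principle in $L^r\cap L^\infty$ gives a real solution, and $f\to0$ in $W^{2,r}\cap W^{1,\infty}$ as $j\to\infty$. Then
\[
\nabla\cdot\big(\varphi^2\nabla(u_j/\varphi)\big)=\varphi\Delta u_j-u_j\Delta\varphi=-\varphi^{\frac{2n}{n-2}}\,u_j/\varphi .
\]
So $u_j/\varphi$ is an eigenfunction with eigenvalue $1$ for the metric $g=\varphi^{\frac4{n-2}}I$.

(c) This follows from (a) and (b), because $W^{2,r}(\R^3)\subset H^{\frac72-\frac3r}$ for $3/2<r\le2$.
\end{proof}

\section{Maxwell's equations}\label{maxwell}

The matrices $a_\nu$ in A1 need not be related to each other. This allows the permittivity and the permeability to be independent.

\begin{theorem}
Let $\varepsilon,\mu$ be real symmetric positive definite matrix functions on $\R^3$, with $\varepsilon-I,\mu-I\in H^s$ and $s>3/2$. Let $\omega\in\R\setminus\{0\}$. If $E,H\in L^2(\R^3)$ solve
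\[
\nabla\times E=i\omega\mu H,\qquad\nabla\times H=-i\omega\varepsilon E,
\]
then $E=H=0$.
\end{theorem}

\begin{proof}
We first check that $E\in H^1_{loc}$. Since $\nabla\times E\in L^2$, we have $E=F+\nabla\varphi$ with $F\in H^1$. From $\nabla\cdot(\varepsilon E)=0$ we get
\[
\nabla\cdot(\varepsilon\nabla\varphi)=-\nabla\cdot(\varepsilon F).
\]
As $\varepsilon$ is continuous and $\varepsilon F\in L^6$, interior regularity gives $\nabla\varphi\in L^6_{loc}$. Since $\nabla\varepsilon\in L^3$, the right side is in $L^2$ and $|\nabla\varepsilon||\nabla\varphi|\in L^2_{loc}$. Difference quotients then show that $\varphi\in H^2_{loc}$. The same argument applies to $H$.

We now use the identities
\begin{gather*}
\nabla E_l=\partial_lE+e_l\times(\nabla\times E),\qquad
\nabla\cdot(\varepsilon\partial_lE)=-\nabla\cdot((\partial_l\varepsilon)E),\\
\nabla\cdot(e_l\times H)=i\omega(\varepsilon E)_l .
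\end{gather*}
They give, for $l=1,2,3$,
\begin{multline*}
-\nabla\cdot(\varepsilon\nabla E_l)+\nabla\cdot\Big(i\omega\big[\varepsilon(e_l\times\mu H)-e_l\times H\big]-(\partial_l\varepsilon)E\Big)\\
-\omega^2((\varepsilon-I)E)_l=\omega^2E_l .
\end{multline*}
The equations for $H_l$ follow by exchanging $(E,\varepsilon,\omega)$ and $(H,\mu,-\omega)$. This is a system \eqref{L} with $m=6$, $b=0$, $c\in H^{s-1}$ and $W\in L^2$. Theorem \ref{main} applies.
\end{proof}

\section{Appendix}

Let $\alpha=s-n/2>0$. The first lemma describes the oscillation of the coefficients by a square summable sequence. We use $A(B)$ from Section \ref{local} and $\epsilon$ from \eqref{small}.

\begin{lemma}\label{cubes}
There are numbers $e_Q\ge0$, indexed by the dyadic cubes of side $r_Q\le1$, such that $\sum e_Q^2\lesssim\epsilon^2$ and such that every ball $B$ of radius $\ell$ meets a cube $Q$ with
\[
A(B)\le e_Q\min(1,\ell/r_Q).
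\]
\end{lemma}

\begin{proof}
Let $h_j,b_j,c_j$, $j\ge0$, be the Littlewood--Paley pieces of $a-a^0$, $b$ and $c$. For a cube $Q$ of side $r=2^{-j}$ put
\[
d_Q=\sup_Q\big(|h_j|+r|\nabla h_j|+r|b_j|+r|c_j|\big),\qquad
D_Q=\sum_{i\ge j}\Big(\sum_{Q'\subset Q,\ r_{Q'}=2^{-i}}d_{Q'}^2\Big)^{1/2}.
\]
Sobolev embedding on each cube and the frequency localization give
\[
\sum_{r_Q=r}d_Q^2\lesssim r^{-n}\big(\|h_j\|_{L^2}^2+r^2\|b_j\|_{L^2}^2+r^2\|c_j\|_{L^2}^2\big)\lesssim r^{2\alpha}\epsilon^2 .
\]
By Minkowski's inequality the same bound holds for $D_Q$. So $e_Q=Cr_Q^{-\alpha/2}D_Q$ is square summable, as required.

Given $B$, let $j_0$ be the least nonnegative integer with $2^{-j_0}\le\ell$. Let $D_j$ be the largest $D_Q$ among the cubes of side $2^{-j}$ which meet $B$. A piece with $j<j_0$ contributes $\lesssim2^j\ell D_j$ to $A(B)$.

The pieces with $j\ge j_0$ together contribute $\lesssim D_{j_0}$. Indeed, on a cube $Q$ of side $2^{-j_0}$ the quantities
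\[
\sum_{j\ge j_0}\|h_j\|_{L^\infty(Q)},\qquad\sum_{j\ge j_0}\big\||b_j|+|c_j|\big\|_{L^n(Q)}
\]
are at most $D_Q$, and $B\cap B(y,1)$ meets a bounded number of such cubes. Hence
\[
A(B)\lesssim\sum_{j\le j_0}\min(1,2^j\ell)D_j\lesssim\max_{j\le j_0}2^{j\alpha/2}\min(1,2^j\ell)D_j ,
\]
and the lemma follows if $C$ is large.
\end{proof}

The second lemma was used in Step 3 of the proof of Theorem \ref{main}.

\begin{lemma}\label{blow}
Let $f\in H^s$ and $g\in H^{s-1}$. As $r\to0$, we have $f(r\,\cdot)\to f(0)$ in $H^s_{loc}$ and $rg(r\,\cdot)\to0$ in $H^{s-1}_{loc}$. The same holds after composition with a fixed smooth diffeomorphism.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty$. Splitting into low and high frequencies and scaling, we obtain
\begin{align*}
\|\chi f(r\,\cdot)\|_{H^s}&\lesssim\|f\|_{L^\infty}+r^\alpha\|f\|_{\dot H^s},\\
\|r\chi g(r\,\cdot)\|_{H^{s-1}}&\lesssim\|g\|_{L^n}+r^\alpha\|g\|_{\dot H^{s-1}} .
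\end{align*}
So these maps are uniformly bounded on $H^s$ and $H^{s-1}$ for $r\le1$. The convergence is clear for test functions, and follows in general by density. Composition with a smooth diffeomorphism is continuous on local Sobolev spaces.
\end{proof}

\end{document}
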